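# Embeddings of $\mathrm{PSL}_2(q)$ in reductive groups and torsion points of Steinberg cross-sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q\ge4$ be a power of a prime $p$, let $H$ be $\mathrm{PSL}_2(q)$ or $\mathrm{PGL}_2(q)$, and let $B$ be a Borel subgroup of $H$. We determine all extensions to $H$ of a homomorphism from $B$ to a complex simple algebraic group $G$, whenever $p$ is very good for $G$ and in some further cases. They correspond bijectively to the solutions of $g^e=1$ in an explicit subvariety of $G$ that generalises Steinberg's cross-section, where $e$ is the order of a non-split torus of $H$. The proof compares the complex and $p$-adic solutions of a differential equation.

This gives a uniform proof of Kostant's conjecture, with uniqueness. For $q=16,25,31,41,49,61$, and in every characteristic other than $p$, we also classify the subgroups $\mathrm{PSL}_2(q)$ of $E_8$ with trivial centraliser and no fixed vector on the Lie algebra. For the last three values we deduce the corresponding maximal subgroups of the finite groups of type $E_8$.

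## 1 Introduction

A finite subgroup of a simple algebraic group is *Lie primitive* if it lies in no proper closed subgroup of positive dimension. Such subgroups are the main obstacle to listing the maximal subgroups of the finite exceptional groups. Craven has settled types $F_4$ and $E_6$ [4] and most of $E_7$ [5]. For $E_8$ the candidate socles are known [20, 24], and many of them are groups $\mathrm{PSL}_2(q)$.

The method of Cohen, Griess and Lisser [3], Griess and Ryba [9, 10] and Pachera [26] is to embed a Borel subgroup of $\mathrm{PSL}_2(q)$ and search by computer for the remaining generator. Each pair of groups needs its own computation, and so does each characteristic dividing the order of the subgroup. Serre [27] gave a uniform existence proof for $\mathrm{PSL}_2(2h+1)$ and $\mathrm{PGL}_2(h+1)$, where $h$ is the Coxeter number, when the field of definition is prime. Here we solve the extension problem in closed form for all prime powers.

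Throughout, $q\ge4$ is a power of $p$, and $H$ is $\mathrm{PSL}_2(q)$ or $\mathrm{PGL}_2(q)$. Put
$$\varepsilon=|\mathrm{PGL}_2(q):H|,\qquad d=(q-1)/\varepsilon,\qquad e=(q+1)/\varepsilon,\qquad \zeta=\exp(2\pi i/d).$$
Let $B=U\rtimes\langle s\rangle$ be the stabiliser of $\infty$. Here $U$ consists of the maps $u(b):y\mapsto y+b$ for $b\in\mathbb F_q$, and $s:y\mapsto\omega y$ with $\omega$ of order $d$. Let $C\le H$ be a non-split torus, cyclic of order $e$. Let $G$ be a connected reductive group over $\mathbb C$, with Lie algebra $\mathfrak g$ and root system $\Phi$.

**Definition 1.1.** For a homomorphism $\beta:B\to G$ put $M=C_G(\beta(U))^\circ$, $S=Z(M)^\circ$ and $\dot w=\beta(s)$. We call $\beta$ *admissible* if $\beta(U)\le S$ and one of the following holds:

(a) $C_G(\beta(U))$ is connected.

(b) $M$ is a maximal torus, $\dot w$ fixes no non-zero vector of $\operatorname{Lie}M$, and $\dim C_G(g)\ge|\Phi|/d$ whenever $g^e=1$.

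If $G$ is simple and $p$ is very good for $G$, then every $\beta$ is admissible (Lemma 2.2).

Given an admissible $\beta$, choose $A\in\operatorname{Lie}S$ with $C_G(A)=M$ and $\operatorname{Ad}(\dot w)A=\zeta A$; this is possible by Lemma 2.3. Choose an open sector $\Theta\subset\mathbb C$ of angle $2\pi/d$ with no non-zero eigenvalue of $\operatorname{ad}A$ on its boundary. The eigenspaces of $\operatorname{ad}A$ with eigenvalue in $\Theta$ span the Lie algebra of a unipotent group $U_\Theta$. Set
$$\Sigma=U_\Theta\,\dot w .$$

**Theorem 1.2.** *Let $\beta$ be admissible. There is a $C_M(\dot w)$-equivariant bijection*
$$\{\rho:H\to G\mid\rho|_B=\beta\}\ \longleftrightarrow\ \{g\in\Sigma\mid g^e=1\}.$$
*Under it, $g$ is conjugate to $\rho(c)$, for a generator $c$ of $C$ that does not depend on $\rho$.*

When $M$ is a torus and $\dot w$ lifts a Coxeter element, $\Sigma$ is Steinberg's cross-section of the regular classes. This yields the following form of Kostant's conjecture, previously established one group at a time.

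**Theorem 1.3.** *Let $G$ be simple of adjoint type, and suppose $2h+1$ is a prime power. Then $G$ has exactly one conjugacy class of subgroups $\mathrm{PSL}_2(2h+1)$ with finite centraliser.*

For $E_8$ we can also treat characteristics dividing $|H|$.

**Theorem 1.4.** *Let $q\in\{16,25,31,41,49,61\}$ and $G=E_8(k)$, with $k$ algebraically closed of characteristic $\ell\ge0$, $\ell\ne p$. Table 1 lists the conjugacy classes of subgroups $H\cong\mathrm{PSL}_2(q)$ with $C_G(H)=1$ and $\mathfrak g^H=0$. Every Lie primitive $H$ is listed. Every listed $H$ is Lie primitive, except possibly when $(q,\ell)=(25,3)$.*

| $q$ | $\ell$ | Classes of embeddings | $N_G(H)$ (number of classes of subgroups) |
|---|---|---|---|
| 16 | $\ne17$ | 8 | $H$ (2) |
| 16 | $17$ | 0 | none |
| 25 | $\ne13$ | 8 | $\mathrm{PGL}_2(25)$ (3), $H.2$ (1) |
| 25 | $13$ | 1 | $\mathrm{P\Gamma L}_2(25)$ (1) |
| 31 | $\ne2$ | 7 | $\mathrm{PGL}_2(31)$ (3), $H$ (2) |
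| 31 | $2$ | 1 | $\mathrm{PGL}_2(31)$ (1) |
| 41 | $\ne7$ | 6 | $H$ (3) |
| 41 | $7$ | 2 | $H$ (1) |
| 49 | $\ne5$ | 4 | $H$ (1) |
| 49 | $5$ | 2 | $H.2$ (1) |
| 61 | any | 2 | $H$ (1) |

*Table 1. The groups $H.2$ are different from $\mathrm{PGL}_2(q)$.*

**Corollary 1.5.** *Let $q\in\{41,49,61\}$ and let $r$ be a power of a prime $\ell\ne p$. Then $H=\mathrm{PSL}_2(q)$ embeds in $E_8(r)$ if and only if:*

1. *for $q=41$, $r$ is a square modulo $41$ and $r\equiv0,\pm1\bmod7$;*
2. *for $q=49$, $r\equiv0,\pm1\bmod5$;*
3. *for $q=61$, $r$ is a square modulo $61$.*

*The classes and normalisers are then those of Table 1. The normaliser is maximal exactly when $r$ is the least power of $\ell$ satisfying the condition.*

In characteristic not dividing $|H|$, the entries for $q=61$ and $q=41$, the three classes of $\mathrm{PGL}_2(31)$ and the four classes of embeddings of $\mathrm{PSL}_2(49)$ are due to [3, 9, 10]. The table shows that not every $\mathrm{PSL}_2(31)$ extends to $\mathrm{PGL}_2(31)$, a question recorded in [26]. It also shows that the four embeddings of $\mathrm{PSL}_2(49)$ have conjugate images, whereas [10] reports two classes of subgroups. The field automorphism accounts for the difference (Proposition 4.4).

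Gross [11] used the quotient map $\mathbb P^1\to\mathbb P^1/H$ in characteristic $p$ to turn known embeddings into rigid local systems, and we run his construction backwards. The complex connections involved belong to the families studied by Jakob and Yun [15] and by Hohl and Jakob [14]; the latter relate their Stokes data to Steinberg's cross-section. Xu and Yi [32] prove overconvergence of related connections, with unipotent monodromy, using the geometric Langlands correspondence. Our main new step is a direct convergence proof, Proposition 3.5.

Section 2 collects background material. Theorem 1.2 is proved in Section 3, and the applications in Section 4.

## 2 Background material

### 2.1 Fixed vectors

**Lemma 2.1.** *Let $V$ be a module for $H=\mathrm{PSL}_2(q)$ over an algebraically closed field of characteristic $\ne p$. If $V^H=0$, then $\dim V^U\le 2\dim V/(q+1)$.*

*Proof.* For a non-trivial simple module $N$, write $h^1=\dim H^1(H,N)$. By [2, 13], one of the following holds:

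- $(\dim N,\dim N^U)$ is $(q+1,2)$ or $(\frac{q+1}2,1)$, and $h^1=0$;
- $(\dim N,\dim N^U)=(q,1)$ and $h^1\le1$;
- $\dim N\ge\frac{q-1}2$, $N^U=0$ and $h^1\le1$.

In each case $\dim N^U+j\le2(\dim N+j)/(q+1)$ for $0\le j\le h^1$. Since $H$ is perfect and $V^H=0$, the number of trivial composition factors of $V$ is at most the sum of $h^1$ over the other factors (see [24]). Adding the inequalities gives the result. ∎

### 2.2 The image of a Borel subgroup

**Lemma 2.2.** *If $G$ is simple and $p$ is very good, every $\beta$ is admissible of type (a). In general, if $\beta(U)\le S$, then $C_G(\beta(U))/M$ is a $p$-group.*

*Proof.* A very good prime is not a torsion prime, so $\beta(U)$ lies in a torus and has connected centraliser [30, §2]. It also does not divide $|Z(M):S|$, so $\beta(U)\le S$. For the second assertion, the centraliser of a semisimple $p$-element in a connected reductive group has a $p$-group as component group [30, §2]. Apply this to one generator of $\beta(U)$ at a time. ∎

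Let $K=\mathbb C_p$, with ring of integers $\mathcal O$, and write $[a]$ for the Teichmüller lift of $a\in\mathbb F_q$. We identify $K$ with $\mathbb C$ as abstract fields in such a way that $[\omega]=\zeta$. Absolute values are always $p$-adic.

Fix $\varpi$ with $\varpi^{p-1}=-p$. Dwork's series $D(y)=\exp(\varpi(y-y^q))$ has radius of convergence greater than $1$, and $\psi(b)=D([b])$ is a non-trivial additive character of $\mathbb F_q$ [8].

Suppose $\beta(U)\le S$. Let $\Lambda$ be the cocharacter lattice of $S$, and $w$ the automorphism of $\Lambda$ induced by $\dot w$. There is a unique $\bar A\in\Lambda\otimes\mathbb F_q$ with
$$\chi(\beta(u(b)))=\psi(\chi(\bar A)b)$$
for all characters $\chi$ of $S$. It satisfies $w\bar A=\omega\bar A$, and no non-zero weight of $S$ on $\mathfrak g$ vanishes on it.

**Lemma 2.3.** *An element $A$ as in the introduction exists. Without changing $\Sigma$, we may assume that $A\in\Lambda\otimes\mathcal O$ and that $A$ reduces to $\bar A$.*

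*Proof.* Apply the idempotent $\frac1d\sum_j\zeta^{-j}w^j$ to any lift of $\bar A$. The result is a $\zeta$-eigenvector lifting $\bar A$, so its centraliser is $M$. The maximal ideal of $\mathcal O$ contains $p\mathbb Z_{(p)}[i]$, which is dense in $\mathbb C$. These lifts are therefore dense in the complex eigenspace, and a small complex perturbation of $A$ does not change $U_\Theta$. ∎

We take $A$ to be of this form from now on.

### 2.3 Stokes data

Let $x^d=t$. A *marked connection* is a pair $(\nabla,\varphi)$ of the following kind.

- $\nabla$ is an equation $\mathrm dF/\mathrm dt=NF$, with $N\in\mathfrak g\otimes\mathbb C[t^{\pm1}]$, that is regular singular at $0$.
- $\varphi\in G(\mathbb C((1/x)))$ satisfies $\varphi(\zeta x)=\varphi(x)\dot w^{-1}$, and $\varphi\exp(\varpi Ax)$ is a formal solution of $\nabla$.

Pairs are taken up to the action of $G(\mathbb C[t^{\pm1}])$. Every $G$-bundle on $\mathbb G_m$ is trivial, so nothing is lost by using the trivial bundle.

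**Proposition 2.4.** *Marked connections correspond bijectively and $C_M(\dot w)$-equivariantly to elements $g\in\Sigma$. The monodromy around $t=0$ is conjugate to $g^{-1}$.*

*Proof.* We use the local classification in [1, Appendix A]. Germs at $x=\infty$ of connections with a chosen formal solution $\varphi\exp(\varpi Ax)$ are classified by their Stokes factors, one for each singular direction. Each factor ranges freely over the unipotent group belonging to the eigenvalues of $\operatorname{ad}A$ on one ray, and this ray turns with the direction.

Such marked germs have no automorphisms. Hence a germ descends to the variable $t$, with the stated symmetry of $\varphi$, exactly when rotation through $2\pi/d$ conjugates its Stokes factors by $\dot w$. It is then specified by the factors whose rays lie in $\Theta$. Their ordered product $v$ ranges bijectively over $U_\Theta$.

Continuing a solution from $x$ to $\zeta x$ multiplies it on the right by $\dot w^{-1}v$. Put $g=v^{-1}\dot w$. Finally, a germ at $\infty$ extends uniquely to a connection on $\mathbb G_m$ that is regular singular at $0$. ∎

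In particular, $g^e=1$ if and only if the pull-back of $\nabla$ along $t=z^e$ extends without singularities to the affine $z$-line.

### 2.4 Radii of convergence

Let $\mathcal N$ be a differential module of rank $n$ on a $p$-adic annulus with coordinate $x$. At the Gauss point $\log|x|=\lambda$, its *breaks* $b_1(\lambda)\ge\dots\ge b_n(\lambda)\ge0$ are the negative logarithms of the intrinsic subsidiary radii. A module is *pure* if its breaks are equal. We use the following facts from [17, Chapters 9–12], in particular Theorems 9.6.1, 10.6.2, 11.3.2 and 12.4.2.

**(R1)** At a Gauss point, $\mathcal N$ is a direct sum of pure modules. The tensor product of pure modules with breaks $b\ge b'$ has breaks at most $b$, and is pure of break $b$ if $b>b'$. Substituting $x=v^j$ with $p\nmid j$ does not change the breaks.

**(R2)** Each $b_i$ is continuous, and each $b_1+\dots+b_i$ is convex.

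**(R3)** If $b_1+\dots+b_i$ is affine and $b_i>b_{i+1}$ on an open annulus, then $\mathcal N$ has a unique direct sum decomposition there separating the first $i$ breaks.

**(R4)** If $\mathcal N$ extends over the disc about $x=0$, then $b_1(\lambda-\delta)\le\max(0,b_1(\lambda)-\delta)$ for $\delta\ge0$. If also $b_1(\lambda)=0$, then $\mathcal N$ is trivial on $\log|x|<\lambda$.

**(R5)** The rank one module $\mathcal L_\kappa$ with solution $\exp(\varpi\kappa x)$ has break $\max(0,\lambda+\log|\kappa|)$.

## 3 Extending a Borel subgroup

### 3.1 General strategy

By Proposition 2.4, we must match extensions of $\beta$ with marked connections for which $g^e=1$. There are three steps.

1. Lift $\mathbb P^1\to\mathbb P^1/H$ to an $H$-cover of a $p$-adic disc of radius slightly greater than $1$.
2. Show that $\varphi$ converges $p$-adically for $|x|>1$.
3. Deduce that $\nabla$ becomes trivial on the cover, so that $H$ acts on its solutions.

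### 3.2 A $p$-adic quotient map

**Construction 3.1.** Put $X=y^q-y$, and define $f:\mathbb P^1_K\to\mathbb P^1_K$ by
$$t=f(y)=(1+X^{q-1})^e/X^{qd}.$$

The reduction of $f$ has degree $|H|$, and substitution shows that it is invariant under $B$ and under $y\mapsto-1/y$. It is therefore the quotient by $H$. It is étale over $\mathbb G_m$, with poles $\mathbb P^1(\mathbb F_q)$ and zeros $\mathbb F_{q^2}\setminus\mathbb F_q$.

For $R>1$ let $\mathcal Y$ be the preimage of the disc $|t|<R$.

**Lemma 3.2.** *If $R$ is close enough to $1$, the following hold.*

1. *$\mathcal Y$ is the complement of $q+1$ disjoint closed discs in $\mathbb P^1$. The preimage of $1<|t|<R$ consists of one annulus around each disc.*
2. *$H$ acts on $\mathcal Y$ with quotient map $f$, freely away from $t=0$. The stabilisers above $0$ are the conjugates of $C$. The annuli are permuted transitively, and the annulus $\mathcal A$ in $|y|>1$ has stabiliser $B$.*
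3. *On $\mathcal A$ there is a $U$-invariant function $x$ with $x^d=t$ and $x(sy)=\zeta x(y)$. There is also an analytic map $E:\mathcal A\to S$ with*
$$\mathrm dE=\varpi AE\,\mathrm dx,\qquad E(uy)=E(y)\beta(u)^{-1}\quad(u\in U),\qquad E(sy)=\dot wE(y)\dot w^{-1}.$$

*Proof.* On the residue disc of each point of $\mathbb P^1(\mathbb F_q)$, the function $f$ has one pole and no zero. This gives (1).

Finite étale covers of $\mathbb G_m$ in characteristic $p$ lift uniquely, with their automorphisms, to a strict neighbourhood of $|t|=1$ (see [7]). So $H$ acts above such a neighbourhood. On each residue disc above $|t|<1$, the function $f$ is the $e$-th power of a coordinate, so the action extends over these discs. This gives (2).

For (3), put $x=X(1+X^{1-q})^{e/d}$. Then $x^d=t$ and $|x-X|<1$. By Hensel's lemma there is a unique coordinate $\eta$ on $\mathcal A$ with $\eta^q-\eta=x$ and $|\eta-y|<1$. The element $s$ acts by $\eta\mapsto\zeta\eta$. The element $u(b)$ acts as the deck transformation of $\eta\mapsto\eta^q-\eta$ that is close to $\eta+[b]$. By Hensel's lemma again, this transformation is defined on a whole disc of radius greater than $1$, and it sends $0$ to $[b]$.

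Let $E$ be the power series $\exp(\varpi A(\eta^q-\eta))$. If $\chi(\bar A)=a$, then
$$\chi(E)=D([a]\eta)^{-1}\exp\big(\varpi(\chi(A)-[a])(\eta^q-\eta)\big).$$
Hence $E$ converges on a disc of radius greater than $1$, and $E([b])=\beta(u(b))^{-1}$. On this disc $E\circ u(b)$ and $E$ solve the same equation, so they differ by the constant $E([b])$. The formula for $s$ follows from $\operatorname{Ad}(\dot w)A=\zeta A$. ∎

### 3.3 Convergence of the formal solution

Fix a marked connection $(\nabla,\varphi)$ with $g^e=1$ and a faithful $G$-module $V$ of dimension $n$. Let $\mathcal V$ be the associated differential module in the variable $x$.

**Lemma 3.3.** *The series $\varphi$ converges for large $|x|$.*

*Proof.* After a gauge transformation in $\mathrm{GL}(V)$ over $K(x)$, we may assume $\varphi=\sum_{j\ge0}\varphi_jx^{-j}$ with $\varphi_0=1$ and $\varphi_1=0$. The equation then has matrix $\varpi A+\sum_{i\ge2}C_ix^{-i}$, convergent near $\infty$. Comparing coefficients,
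$$-(j-1)\varphi_{j-1}=\varpi[A,\varphi_j]+\sum_{i\ge2}C_i\varphi_{j-i}.$$
The equation of index $j$ expresses the component of $\varphi_j$ in the image of $\operatorname{ad}A$ in terms of earlier coefficients. The equation of index $j+1$ does the same for the component in the kernel, with one division by $j$. Thus $|\varphi_j|\le c_0^j/|j!|\le(c_0p)^j$ for some constant $c_0$. ∎

For $a\in\mathbb F_q$, let $V_a$ be the sum of the eigenspaces of $A$ whose eigenvalue reduces to $a$. Then $\beta(u(b))$ acts on $V_a$ as $\psi(ab)$. Put $n_a=\dim V_a$ and $\mathcal N_a=\mathcal V\otimes\mathcal L_{-[a]}$.

At a Gauss point $\lambda>0$, let $\mathcal P_a$ be the summand of $\mathcal V$ that accounts for the breaks of $\mathcal N_a$ smaller than $\lambda$. By (R1) and (R5),
$$\mathcal P_a\otimes\mathcal L_{-[a']}\ \text{ is pure of break }\lambda\text{ for every }a'\ne a.\tag{3.1}$$
So the $\mathcal P_a$ have no composition factors in common, and their sum is direct.

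Call $\lambda$ *split* if $\operatorname{rank}\mathcal P_a\ge n_a$ for all $a$. Equality then holds for all $a$, and the other $n-n_a$ breaks of $\mathcal N_a$ equal $\lambda$. Being split is an open condition by (R2), and all large $\lambda$ are split by Lemma 3.3. Let $\lambda_0\ge0$ be minimal such that every $\lambda>\lambda_0$ is split.

**Lemma 3.4.** *The horizontal endomorphism $\varphi A\varphi^{-1}$ extends analytically to $\log|x|>\lambda_0$.*

*Proof.* By (R3), the projections onto the $\mathcal P_a$ are analytic and horizontal on this annulus. Near $\infty$ they are the conjugates by $\varphi$ of the projections onto the $V_a$. Hence $\theta=\varphi\,\beta|_U\,\varphi^{-1}$ extends to the annulus.

Put $Z=C_G(\beta(U))$. The $G$-orbit of $\beta|_U$ is closed and isomorphic to $G/Z$. By the identity principle, $\theta$ takes all its values in this orbit. In case (a) we have $Z=C_G(A)$, and we finish by composing with the morphism $G/Z\to\mathfrak g$ given by $yZ\mapsto\operatorname{Ad}(y)A$.

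Suppose we are in case (b), and put $m=|\Phi|/d$. We first show that the restriction map
$$H^1_{\rm dR}(\mathbb G_m,\operatorname{ad}\nabla)\longrightarrow H^1_{\rm dR}(K((t)),\operatorname{ad}\nabla)\tag{3.2}$$
is injective. At $\infty$, the connection $\operatorname{ad}\nabla$ has irregularity $m$ and no formal horizontal section. The algebraic index formula therefore shows that the source has dimension $m$. The target has dimension $\dim C_G(g)\ge m$. On the $z$-line, where the connection is non-singular at $0$, every local class is represented by a global form with a simple pole. Taking $\mu_e$-invariants shows that (3.2) is surjective, hence bijective.

The fixed points of $\theta$ form a direct summand $\mathcal T$ of $\operatorname{ad}\nabla$ on the annulus, and $\mathcal T$ descends to the variable $t$. It is associated with a finite étale cover with group $\Pi\rtimes\langle w\rangle$, acting faithfully on $\operatorname{Lie}M$. Here $\Pi=Z/M$ is a $p$-group by Lemma 2.2. In the variable $x$, the $\Pi$-cover is trivial near $\infty$, so it extends to the disc $\log|x|>\lambda_0$ centred at $\infty$. Since $\varphi A\varphi^{-1}$ is a section of $\mathcal T$, it suffices to show that this cover is trivial.

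Suppose instead that the largest open disc on which it is trivial is $\log|x|>\lambda_1$, with $\lambda_1>\lambda_0$. Extend scalars and rescale so that the corresponding closed disc is a unit disc. The cover splits over one residue class, so its canonical reduction is étale at one point. Its discriminant has no zeros on the disc, so the reduction is étale everywhere.

This reduction is non-trivial, since otherwise the cover would split on a larger disc. A non-trivial étale cover of the affine line is wildly ramified at infinity. Thus, near the circle $\log|x|=\lambda_1$, the module $\mathcal T$ is the overconvergent isocrystal on $\mathbb G_m$ attached to a representation with positive Swan conductor. By the Grothendieck–Ogg–Shafarevich formula [18, §4.3], its first cohomology is non-zero. So there is a $\mathcal T$-valued form $\nu$, on a thin annulus $\mathcal A_1$ about this circle in the $t$-line, that is not exact on any such annulus.

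On either side of the circle, the cover is a disjoint union of annuli. Their stabilisers map onto $\langle w\rangle$, so they contain conjugates of $w$ by the Schur–Zassenhaus theorem. They therefore fix no non-zero vector of $\operatorname{Lie}M$. Hence $\nu$ is exact on both sides.

Cover $\mathbb P^1$ by $\mathcal A_1$ and the two open discs bounded by the circle. Take $\nu$ on $\mathcal A_1$, zero on the two discs, and the two primitives on the overlaps. This is a Čech–de Rham cocycle, and by rigid GAGA it defines an element of the kernel of (3.2). So it is a coboundary. Projecting from $\operatorname{ad}\nabla$ to $\mathcal T$ shows that $\nu$ is exact on $\mathcal A_1$, a contradiction. ∎

**Proposition 3.5.** *The series $\varphi$ converges for $|x|>1$.*

*Proof.* For each eigenvalue $\kappa$ of $A$ on $V$, take the $\kappa$-eigenbundle of the endomorphism in Lemma 3.4, and let $\mathcal M_\kappa$ be its tensor product with $\mathcal L_{-\kappa}$. Near $\infty$ this module is trivialised by $\varphi$. It therefore extends to the disc $\log|x|>\lambda_0$, with coordinate $1/x$.

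At every $\lambda>\lambda_0$, the breaks of $\mathcal M_\kappa$ are smaller than $\lambda$. Applying (R4) and letting $\lambda$ decrease to $\lambda_0$, we obtain
$$b_1(\mathcal M_\kappa,\lambda_0+\delta)\le\max(0,\lambda_0-\delta)\qquad(\delta>0).\tag{3.3}$$
If $\lambda_0=0$, then every $\mathcal M_\kappa$ is trivial on $|x|>1$, and the proposition follows.

Suppose $\lambda_0>0$. By continuity, all breaks of $\mathcal N_a$ at $\lambda_0$ are at most $\lambda_0$, and the number $r_a$ of those smaller than $\lambda_0$ is at most $n_a$. As $\lambda_0$ is not split,
$$n'=\sum_a(n_a-r_a)>0.$$
Let $\Delta(\lambda)$ be the sum, over all $a\in\mathbb F_q$, of the $n-r_a$ largest breaks of $\mathcal N_a$. It is convex by (R2). It has $(q-1)n+n'$ terms, all equal to $\lambda_0$ at $\lambda_0$. Let $\delta>0$ be small.

At $\lambda_0+\delta$, the module $\mathcal N_a$ has $n-n_a$ breaks equal to $\lambda_0+\delta$. Its other breaks are those of the modules $\mathcal M_\kappa\otimes\mathcal L_{\kappa-[a]}$ with $|\kappa-[a]|<1$. These are at most $\lambda_0-\delta$ by (3.3). Hence
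$$\Delta(\lambda_0+\delta)-\Delta(\lambda_0)\le\delta\big((q-1)n-n'\big).$$

At $\lambda_0-\delta$ we use the hypothesis $g^e=1$. The connection is non-singular on the $z$-line, and $\log|z|=\frac de\log|x|$. By (R4), (R1) and (R5), every break of every $\mathcal N_a$ is at most $\lambda_0-\frac de\delta$.

By continuity, $\operatorname{rank}\mathcal P_a\ge r_a$ at $\lambda_0-\delta$. By (3.1), the module $\mathcal N_a$ then has at least $\sum_{a'\ne a}r_{a'}$ breaks equal to $\lambda_0-\delta$, and these lie among its $n-r_a$ largest. This accounts for $(q-1)(n-n')$ terms of $\Delta$, leaving $qn'$ others. Hence
$$\Delta(\lambda_0-\delta)-\Delta(\lambda_0)\le-\delta\Big((q-1)(n-n')+qn'\,\frac{q-1}{q+1}\Big).$$

Adding the two inequalities and using convexity gives
$$0\le n'\Big(q-2-\frac{q(q-1)}{q+1}\Big)=-\frac{2n'}{q+1},$$
a contradiction. ∎

### 3.4 Proof of Theorem 1.2

Let $(\nabla,\varphi)$ correspond to $g\in\Sigma$ with $g^e=1$. By Lemma 3.2 and Proposition 3.5, the map $F=\varphi(x)E$ is a $G$-valued solution of $f^*\nabla$ on $\mathcal A$. It satisfies $F(\gamma y)=F(y)\beta(\gamma)^{-1}$ for $\gamma\in B$.

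Translating by $H$ shows that $f^*\nabla$ is trivial on all $q+1$ annuli. Its singularities above $t=0$ are removable because $g^e=1$. Glue in trivial connections on the missing discs. This gives a connection on $\mathbb P^1_K$ without singularities, which is algebraic by GAGA and hence trivial.

So $F$ extends to $\mathcal Y$, meromorphically above $0$. The rule
$$F(\gamma y)=F(y)\rho(\gamma)^{-1}\qquad(\gamma\in H)$$
defines a homomorphism $\rho:H\to G$ extending $\beta$.

Near a fixed point of $C$, the solution $F$ is a Laurent series in $z$. Let $c\in C$ be the generator that multiplies $z$ by $\exp(2\pi i/e)$. The singularity is regular, so the same series converges over $\mathbb C$. The complex monodromy is therefore conjugate to $\rho(c)^{-1}$, and $g$ is conjugate to $\rho(c)$.

Conversely, let $\rho$ extend $\beta$. Descend the trivial connection on $\mathcal Y\times G$ by means of $\rho$. This gives a connection on $0<|t|<R$ that becomes non-singular after the substitution $t=z^e$. On $1<|t|<R$, the map $E$ identifies it with the descent by $\dot w$ of the equation $\mathrm dF=\varpi AF\,\mathrm dx$. Glue it to the latter connection on $|t|>1$. By GAGA we obtain a marked connection with $g^e=1$.

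The two constructions are mutually inverse, and they commute with the action of $C_M(\dot w)$. ∎

**Remark.** The theorem does not cover homomorphisms for which $\beta(U)$ lies in no torus, such as $\mathrm{PSL}_2(27)<F_4$ and $\mathrm{PSL}_2(32)<E_8$. Nor does it cover those for which $M$ is not a Levi subgroup.

## 4 Subgroups with finite centraliser

From now on $H=\mathrm{PSL}_2(q)$ unless stated otherwise, and $W$ is the Weyl group of $G$.

Suppose $M=T$ is a maximal torus. Then $w$ is a regular element of order $d$ in $W$, unique up to conjugacy, and $\langle w\rangle$ acts freely on $\Phi$ [28]. A suitable half-plane with $\Theta$ at one end defines a positive system for which $U_\Theta=U^+\cap\dot wU^-\dot w^{-1}$. Thus $w$ has length $m=|\Phi|/d$.

If $w$ fixes no non-zero vector, then each $\langle w\rangle$-orbit of roots sums to zero, and so changes sign in every ordering. In that case $w$ has minimal length in its class.

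### 4.1 Embedding of $\mathrm{PSL}_2(2h+1)$ in a simple group

*Proof of Theorem 1.3.* Here $d=h$ and $e=h+1$. Since $p\nmid h$, the prime $p$ is very good.

If $C_G(H)$ is finite, Lemma 2.1 gives $\dim\mathfrak g^U\le\dim\mathfrak g/(h+1)=\operatorname{rk}G$. So $M=T$ and $w$ is a Coxeter element.

Conversely, take a Coxeter element $w$. Its lifts are conjugate under $T$ and have order $h$. Its $\omega$-eigenspace over $\mathbb F_q$ is a line, and each non-zero $\bar A$ on this line defines a homomorphism $\beta$. The corresponding $A$ is a non-zero $\zeta$-eigenvector of $w$, hence regular, so $M=T$. Diagonal automorphisms of $H$ permute the choices of $\bar A$ transitively. We may therefore fix $\beta$, whose centraliser $T^w$ is finite.

In the simply connected cover, $\Sigma$ lifts to a cross-section of the regular classes [29, Theorem 1.4]. The map $1-w$ is surjective on the maximal torus of the cover, so conjugation by $T^w$ realises multiplication of these classes by every central element. Thus the $T^w$-orbits on $\Sigma$ correspond to the regular classes of $G$ (compare [14]).

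A regular element with $g^{h+1}=1$ has positive Kac coordinates with weighted sum $h+1$ [16, Chapter 8]. So one node of mark $1$ has label $2$, and all other labels are $1$. In the adjoint group this describes exactly one class. Now apply Theorem 1.2. ∎

### 4.2 Embedding of the Borel subgroup in $E_8$

Let $q$, $k$ and $G$ be as in Theorem 1.4.

**Lemma 4.1.** *If $H<G$ and $\mathfrak g^H=0$, then $U$ lies in a maximal torus $T$, and $C_G(U)^\circ=T$.*

*Proof.* We have $\dim\mathfrak g^U\le496/(q+1)$ by Lemma 2.1, and $\dim\mathfrak g^U\equiv248\bmod d$. So $\dim\mathfrak g^U=8$, unless $q=16$ and $\dim\mathfrak g^U=23$. The latter would give involutions of trace $8$, whereas involutions have trace $24$ or $-8$.

Two commuting semisimple elements of $G$ lie in a torus, which settles the odd $q$. For $q=16$, the subgroups in a maximal chain of $U$ have centralisers of dimensions $120,56,24,8$. The first two have types $D_8$ and $2D_4$. An involutory automorphism of $2D_4$ with fixed dimension $24$ is inner, with fixed type $8A_1$. An involutory automorphism of $8A_1$ with fixed dimension $8$ is also inner. So each generator lies in the connected centraliser of the previous ones, and $U$ lies in a torus. ∎

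**Lemma 4.2.** *Consider the embeddings $\beta:B\to G$ with $\beta(U)\le T=C_G(\beta(U))^\circ$.*

1. *For $q=41,49,61$ there are two classes, interchanged by the diagonal automorphism.*
2. *For $q=16,25,31$ there is one class. The same holds for the Borel subgroups of $\mathrm{PGL}_2(25)$ and $\mathrm{PGL}_2(31)$.*
3. *The centraliser of $\beta$ is trivial, except for $q=16$. In that case it is generated by an involution $\iota$ inverting $T$.*

*Proof.* Here $d\in\{12,15,20,24,30\}$. The characteristic polynomial of $w$ is a power of the $d$-th cyclotomic polynomial, so $\det(1-w)=1$. Hence $T^w=1$, and the lifts of $w$ are conjugate and have order $d$. The classes of $\beta$ therefore correspond to the $C_W(w)$-orbits of regular eigenvectors $\bar A$, and the centraliser of $\beta$ is isomorphic to the stabiliser of $\bar A$.

For $d=15,20,24,30$ the eigenspace is a line. The group $C_W(w)$ is cyclic of order $30,20,24,30$ respectively, and acts faithfully on the corresponding complex line [28].

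We claim that every non-zero $\bar A$ is regular. Otherwise the roots vanishing on it form a $w$-stable subsystem. This has rank $8$, and its lattice has index divisible by $q$. The possible indices of such subsystems are $1,\dots,6,8,9,16$. The index $16$ occurs only for $8A_1$, whose $16$ roots admit no free action of a group of order $15$. This proves the claim, and the assertions for these $d$ follow by counting orbits on $\mathbb F_q^\times$.

For $d=12$ and $q=25$ the eigenspace is a plane, on which $C_W(w)$ acts as an irreducible reflection group of order $288$ [28]. This order is prime to $5$, so the stabiliser of a regular $\bar A$ fixes a regular lift and is trivial. The reflections fix at least three lines, which leaves at most $624-72<2\cdot288$ regular vectors. One exists by the case $d=24$, so there is exactly one orbit. ∎

The group $\beta(B)$ lies in no proper parabolic subgroup. Indeed, a parabolic subgroup containing $\beta(U)$ contains $T$, and if it also contains $\dot w$, then $w$ fixes a non-zero cocharacter.

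### 4.3 Embedding of $\mathrm{PSL}_2(q)$ in $E_8(\mathbb C)$

Name the nodes of the extended Dynkin diagram by their marks. They form a chain $1,2,3,4,5,6,4',2'$, with $3'$ joined to $6$. The classes with $g^e=1$ correspond to labellings by non-negative integers with weighted sum $e$ [16, Chapter 8]. The set $J$ of nodes labelled $0$ is the Dynkin diagram of $C_G(g)$, and its marks add up to at least $30-e$.

Inspection of the diagram shows that this forces $\dim C_G(g)\ge m=240/d$ in all our cases. For example, for $e=13$ we need a sum of at least $17$, while subdiagrams with fewer than $12$ roots have sum at most $16$. So every $\beta$ in Lemma 4.2 is admissible of type (b).

Table 2 lists the classes with $\dim C_G(g)=m$. In each of them $C_G(g)$ is a Levi subgroup, because the marks outside $J$ have greatest common divisor $1$.

| Group | $d,e,m$ | Type | Sets $J$ | Classes |
|---|---|---|---|---|
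| $\mathrm{PSL}_2(61)$ | 30, 31, 8 | torus | $\emptyset$ | 1 |
| $\mathrm{PGL}_2(31)$ | 30, 32, 8 | torus | $\emptyset^*$ | 3 |
| $\mathrm{PSL}_2(49)$ | 24, 25, 10 | $A_1$ | $5$; $6$ | 2 |
| $\mathrm{PGL}_2(25)$ | 24, 26, 10 | $A_1$ | $4$; $4'$; $5$; $6^*$ | 6 |
| $\mathrm{PSL}_2(41)$ | 20, 21, 12 | $2A_1$ | $36$; $46$; $54'$ | 3 |
| $\mathrm{PSL}_2(31)$ | 15, 16, 16 | $4A_1$ | $354'3'$; $254'3'$; $2462'$ | 3 |
| | | $A_2+A_1$ | $356$; $464'$ | 2 |
| $\mathrm{PSL}_2(16)$ | 15, 17, 16 | $4A_1$ | $(354'3')^*$; $254'3'$; $2462'$; $352'3'$; $154'3'$; $244'3'$; $1462'$; $1354'$ | 10 |
| | | $A_2+A_1$ | $356$; $464'$; $256$; $562'$; $364'$; $463'$; $454'$; $346$ | 8 |
| $\mathrm{PSL}_2(25)$ | 12, 13, 20 | $A_2+3A_1$ | $2454'3'$; $1454'3'$; $2354'3'$; $13562'$; $2462'3'$; $354'2'3'$ | 6 |
| | | $2A_2$ | $3464'$ | 1 |

*Table 2. Sets are written as strings of nodes. A starred set carries three labellings, and every other set carries one.*

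We also have $\dim C_G(\dot w)=m$. Replacing $e$ by $d$ in the enumeration shows that $C_G(\dot w)$ is a Levi subgroup of the first type listed for each group.

**Lemma 4.3.** *Every $g\in\Sigma$ has $\dim C_G(g)\le m$. The variety $\Sigma$ meets each class of type $A_2+A_1$ or $2A_2$ in Table 2 in two points, and every other class in the table in one point.*

*Proof.* Let $B^+=TU^+$. Since $w$ is elliptic of minimal length, conjugation gives a bijection $U^+\times\Sigma\to U^+\dot wU^+$ by He and Lusztig [12, Theorem 3.6]. As $1-w$ is bijective on $T$, conjugation also gives a bijection
$$B^+\times\Sigma\longrightarrow B^+\dot wB^+.\tag{4.1}$$

Let $g\in\Sigma$. Then $\mathfrak g^g\cap\operatorname{Lie}B^+=0$, and taking orthogonal complements gives $(1-\operatorname{Ad}g)\mathfrak g+\operatorname{Lie}B^+=\mathfrak g$. So the class of $g$ meets $B^+\dot wB^+$ transversally, in dimension $\dim B^++m-\dim C_G(g)$. The intersection contains a free $B^+$-orbit, which proves the first assertion.

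Let $P=LU_P$ be a parabolic subgroup and $z\in Z(L)$. Let $n(P,z)$ be the number of pairs $(g,yP)$ with $g\in\Sigma$ and $y^{-1}gy\in zU_P$. If $C_G(z)=L$, this is the number of conjugates of $z$ in $\Sigma$.

We claim that $n(P,z)$ does not depend on $z$. For a Borel subgroup $B'$, let $V(B',z)$ be the variety of those $g\in zU_P$ for which $(B',gB'g^{-1})$ has relative position $w$. By (4.1), the connected group $P\cap B'$ acts freely on it. Moreover, $n(P,z)$ is the total number of orbits as $B'$ runs over representatives of the $P$-classes of Borel subgroups.

The number of orbits on $V(B',z)$ is finite exactly when $\dim V(B',z)\le\dim(P\cap B')$, and it is then the number of irreducible components. Now $P\cap B'$ contains a maximal torus, hence an element $z'\in zU_P$. The map $g\mapsto gz'^{-1}$ is an isomorphism $V(B',z)\to V(B',1)$. This proves the claim.

Take $L=C_G(\dot w)$ and $z=\dot w$. Suppose $u\dot w\in\Sigma$ is conjugate to $\dot w$. Then
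$$u\cdot\dot wu\dot w^{-1}\cdots\dot w^{d-1}u\dot w^{1-d}=1.$$
The factors belong to $d$ consecutive sectors. Group them into two half-planes, splitting the middle factor if $d$ is odd. Opposite maximal unipotent subgroups meet trivially, so $u=1$. Thus $n(P,z)=1$. Levi subgroups of $E_8$ of the same type are conjugate, so this settles the first type for each group.

The remaining types are $A_2+X$, with $X=A_1$ or $A_2$, and the corresponding first type is $3A_1+X$. Choose parabolic subgroups of these two types inside one parabolic subgroup $Q$ of type $D_4+X$, and take $z=1$. In any pair counted by $n(P,1)$, the element $y^{-1}gy$ lies in the dense $P$-orbit of $U_P$, because $\dim C_G(g)\le\dim L$. For both types, its image in $Q/U_Q$ therefore has Jordan type $(3^2,1^2)$ in $D_4$ and is trivial in $X$.

Let $N\in\mathfrak{so}_8$ have type $(3^2,1^2)$. It lies in the nilradical of exactly one parabolic subalgebra of type $3A_1$, namely the stabiliser of $\operatorname{im}N^2$. It lies in the nilradical of the stabiliser of an isotropic $3$-space exactly when that space is contained in $\ker N$, and there are two such spaces. So the count for $A_2+X$ is twice the count for $3A_1+X$. ∎

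**Proposition 4.4.** *Table 1 is correct in characteristic $0$.*

*Proof.* By Theorem 1.2 and Lemma 4.3, each $\beta$ has $26,8,7,3,2,1$ extensions for $q=16,25,31,41,49,61$ respectively. Together with Lemma 4.2, this gives the numbers of classes of embeddings for odd $q$.

Classes of subgroups are the orbits of $\operatorname{Out}H$ on classes of embeddings. When $C_G(H)=1$, the stabiliser is $N_G(H)/H$. Write $\delta$ for the diagonal automorphism. The cases $q=41,61$ are now immediate.

The eigenvalues of $s$ on $\mathfrak g^U$ are eight primitive $d$-th roots of unity. So $\mathfrak g$ is the sum of four principal series modules, induced from characters of order $d$, and some cuspidal modules of degree $q-1$. For $q=16,25,49$, the field automorphism $\phi$ of order $2$ fixes none of these constituents. An involution of $G$ inducing $\phi$ would have trace $0$, which is impossible.

*The case $q=49$.* There is exactly one cuspidal constituent, since $248=4\cdot50+48$. It is fixed by $\delta$ and moved by $\phi$, so neither $\phi$ nor $\delta\phi$ fixes a class of embeddings. Nor does $\delta$, by Lemma 4.2. The four classes therefore form one orbit.

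*The cases $q=25,31$.* Here $\delta$ preserves the classes of $\beta$ and of $c$. It therefore fixes each class of embeddings that is determined by the class of $\rho(c)$. There are six of these for $q=25$ and three for $q=31$, and they extend to $\mathrm{PGL}_2(q)$. By the $\mathrm{PGL}_2$ rows of Table 2, no others extend, so $\delta$ pairs the remaining classes. This settles $q=31$. For $q=25$, since $\phi$ fixes no class, we obtain three orbits with stabiliser $\langle\delta\rangle$ and one with stabiliser $\langle\delta\phi\rangle$.

*The case $q=16$.* The ten extensions of type $4A_1$ are determined by the class of $\rho(c)$. They are therefore centralised by $\iota$, and lie in $C_G(\iota)$, which has type $D_8$. That group admits only ten classes of embeddings of $H$: eight from the modules $15\oplus1$ and two from the Steinberg module. So $\iota$ pairs the other sixteen extensions, giving eight classes with trivial centraliser. The group $\operatorname{Out}H$ is cyclic of order $4$, and $\phi$ fixes none of these classes, so there are two orbits. ∎

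### 4.4 Embedding of $\mathrm{PSL}_2(q)$ in $E_8$ in positive characteristic

Since $\beta(B)$ lies in no proper parabolic subgroup and has finite centraliser, $\beta$ has only finitely many extensions over $k$ [25]. We may therefore assume $k=\overline{\mathbb F}_\ell$.

Let $\mathcal R$ be a sufficiently large complete discrete valuation ring of characteristic $0$ with residue field $k$. By the proof of Lemma 4.2, each $\beta$ is defined over $\mathcal R$, and the classes of $\beta$ are the same in both characteristics. Let $\mathcal X$ be the $\mathcal R$-scheme of extensions of $\beta$ to $H$.

**Lemma 4.5.**

1. *Every extension of $\beta$ in characteristic $0$ lies in $\mathcal X(\mathcal R)$.*
2. *The morphism $G\times\mathcal X\to\operatorname{Hom}(C,G)$ given by $(y,\rho)\mapsto y\rho|_Cy^{-1}$ is smooth of relative dimension $m$ along the special fibre.*
3. *For $\rho\in\mathcal X(k)$ we have $\dim C_G(\rho(c))=\dim\mathfrak g^{\rho(c)}=m$.*

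*Proof.* In the Bruhat–Tits building, the fixed set of $\beta(U)$ is the apartment of $T$ [31, §3.6]. In this apartment $\dot w$ fixes only the origin. The finite group $\rho(H)$ has a fixed point, which must then be the origin. This proves (1).

Let $\rho\in\mathcal X(k)$. Since $1-w$ is invertible on $\mathfrak g^U$, we have $H^i(B,\mathfrak g)=0$ for all $i$.

Consider the action of $H$ on $\mathbb P^1$ in characteristic $p$, and the local system $\mathcal F$ on $\mathbb G_m$ defined by $\mathfrak g$. It has no coinvariants, because $\mathfrak g$ is self-dual. It is tame at $0$ and has Swan conductor $m$ at $\infty$. Hence $H^2_c(\mathcal F)=0$ and $\dim H^1_c(\mathcal F)=m$.

As $H^1(\mathbb P^1,k)=0$, the equivariant étale cohomology of $\mathbb P^1$ with coefficients in $\mathfrak g$ equals $H^1(H,\mathfrak g)$ in degree $1$, and contains $H^2(H,\mathfrak g)$ in degree $2$. The long exact sequence for the two non-free orbits now gives
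$$0\to\mathfrak g^C\to H^1_c(\mathcal F)\to H^1(H,\mathfrak g)\to H^1(C,\mathfrak g)\to0,$$
and shows that $H^2(H,\mathfrak g)\to H^2(C,\mathfrak g)$ is injective.

By the infinitesimal criterion, $\operatorname{Hom}(H,G)\to\operatorname{Hom}(C,G)$ is smooth at $\rho$. Its relative dimension is $\dim Z^1(H,\mathfrak g)-\dim Z^1(C,\mathfrak g)=m$. The morphism $G\times\mathcal X\to\operatorname{Hom}(H,G)$ is étale because the cohomology of $B$ vanishes. This proves (2).

The fibre over $\rho|_C$ is a finite union of cosets of $C_G(\rho(c))$, so this group has dimension $m$. The exact sequence gives $\dim\mathfrak g^C\le m$, and (3) follows. ∎

*Proof of Theorem 1.4.* Suppose first that $\ell\nmid e$. Then $\operatorname{Hom}(C,G)$ is smooth over $\mathcal R$. By Lemma 4.5 and the finiteness of $\mathcal X(k)$, the scheme $\mathcal X$ is étale along its special fibre. So reduction is a bijection between the extensions in characteristic $0$ and those over $k$. It respects centralisers and automorphisms of $H$, and Proposition 4.4 applies.

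Now suppose $\ell\mid e$. Let $z\in T(\mathcal R)$ represent a class of the first type in Table 2. Let $P$ be a parabolic subgroup whose Levi factor is the centraliser of $z$ in characteristic $0$. The scheme $G\times^PzU_P$ is smooth of relative dimension $248-m$. It maps to $\operatorname{Hom}(C,G)$, because it is flat and its generic fibre does.

Pulling back the morphism of Lemma 4.5(2) shows that the scheme
$$\{(\rho,yP)\mid\rho\in\mathcal X,\ y^{-1}\rho(c)y\in zU_P\}$$
is étale along its special fibre. It has exactly one $\mathcal R$-point, by Lemmas 4.3 and 4.5(1), and hence exactly one $k$-point.

Over $k$, the conjugates of $zU_P$ form an irreducible set of dimension at most $248-m$. By Lemma 4.5(3), the class of the corresponding $\rho(c)$ is dense in it. Call this class $\mathcal C_z$. We have shown that exactly one $\rho\in\mathcal X(k)$ has $\rho(c)\in\mathcal C_z$. It remains to list the classes with $g^e=1$ allowed by Lemma 4.5(3).

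For $q\ne41$, the element $g$ is unipotent, and we use the tables in [19, 23]. There is one class with centraliser of dimension $8$, and one with dimension $10$. Dimension $16$ gives $E_8(a_4)$ and $E_7$; the latter has order $32$ for $\ell=2$ and $17^2$ for $\ell=17$. Dimension $20$ gives $E_8(a_5)$ and $E_7(a_1)$; the latter has order $13^2$ for $\ell=13$. So only one class is possible in each case, and $|\mathcal X(k)|=1$.

For $q=41$, the semisimple part $g_s$ has $\dim C_G(g_s)\le12\ell$.

- If $\ell=7$, then $g_s^3=1$. So $C_G(g_s)$ has type $A_8$, and the unipotent part has Jordan type $(7,2)$. Thus $|\mathcal X(k)|=1$.
- If $\ell=3$, then $g_s^7=1$. Kac coordinates leave three classes, each with centraliser of type $A_4A_2A_1T_1$ and dimension $36$. The unipotent part must have Jordan types $(3,2),(3),(2)$. The three classes of $g_s$ are real but not rational, as $6\nmid248-36$, so the power maps permute them transitively. Hence they are the $7$-parts of the three classes of $z$, and $|\mathcal X(k)|=3$.

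The entries of Table 1 with $\ell\mid e$ now follow from Lemma 4.2. For $(q,\ell)=(16,17)$, the unique extension is centralised by $\iota$, so it is not listed.

Finally we consider Lie primitivity. A Lie primitive subgroup has $C_G(H)=1$ and $\mathfrak g^H=0$. Conversely, suppose a listed $H$ lies in a maximal closed subgroup $X$ of positive dimension. These are classified in [22, 6].

The group $X$ is not parabolic, and $H$ is not involved in $X/X^\circ$, so $H\le X^\circ$. Since $C_G(H)=1$, the group $H$ projects non-trivially to every simple factor of $X^\circ$. It has no non-trivial projective representation of degree less than $12$. This leaves only $D_8$ and, for $\ell=3$, the group $F_4$. The first centralises a non-trivial element of $G$ or a non-zero vector of $\mathfrak g$. The second can contain $H$ only if $q=25$ [20]. ∎

### 4.5 Maximal subgroups of the finite groups

*Proof of Corollary 1.5.* For these $q$, the group $H$ has no non-trivial projective representation of degree less than $20$, and it embeds in no smaller exceptional group [20]. So every copy of $H$ in $G$ is Lie primitive and appears in Table 1.

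Centralisers are trivial. By the Lang–Steinberg theorem, a class of embeddings is therefore realised in $E_8(r)$ exactly when it is stable under the Frobenius map. It then gives a single $E_8(r)$-class, and $N_G(H)\le E_8(r)$.

A class of embeddings is determined by the class of $\beta$ and the class of the semisimple part of $\rho(c)$. The Frobenius map multiplies $\bar A$ by $r$, so it fixes the class of $\beta$ exactly when $r$ is a square in $\mathbb F_q$. This is automatic for $q=49$.

On semisimple classes, the Frobenius map acts as the $r$-th power map.

- For $q=41$ and $\ell\ne7$, the three classes are permuted regularly by $(\mathbb Z/7)^\times/\{\pm1\}$, as shown in Section 4.4.
- For $q=49$ and $\ell\ne5$, the two classes are interchanged by the seventh power map, since it changes the cuspidal constituent. So their stabiliser is the group of squares in $(\mathbb Z/25)^\times$.
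- In the remaining cases there is only one class.

This gives the stated congruences.

If $r$ is not minimal, then $N_G(H)$ lies in a proper subfield subgroup. If $r$ is minimal, then by [21, Theorem 8] a maximal subgroup containing $N_G(H)$ is almost simple. Its socle is either of Lie type in characteristic $\ell$ with untwisted rank at most $4$, or one of the groups listed in [20]. The first kind cannot contain $H$. Among the second, only $H$ itself has order divisible by $|H|$ and contains an element of order $e$. Hence $N_G(H)$ is maximal. ∎
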